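\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\nug}{\nu_{\mathrm{graph}}}

\begin{document}
\title[Conformal measure rigidity]{Conformal measure rigidity for arbitrary Zariski dense discrete subgroups}
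\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a Zariski dense discrete subgroup of a simple Lie group $G_1$ of any rank, and $\nu$ a $\Ga$-conformal measure on its limit set whose Poincar\'e series diverges. Let $\rho:\Ga\to G_2$ be a Zariski dense representation with a boundary map $f$. We prove that $f_*\nu$ is singular to every $\rho(\Ga)$-conformal measure unless $\rho$ extends to an isomorphism $G_1\to G_2$. This removes the rank one hypothesis from a theorem of Kim and Oh, without the regularity and antipodality assumptions of its later extensions. For measurable boundary maps we obtain the same conclusion unless the limit set of the self-joining is a union of fibres of a projection to a partial flag variety.
\end{abstract}
\maketitle

\section{Introduction}
Let $G_1$ and $G_2$ be connected noncompact simple Lie groups with trivial center, viewed as real algebraic groups through their adjoint representations. Fix a Zariski dense discrete subgroup $\Ga<G_1$ and a representation
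$$\rho:\Ga\to G_2$$
with Zariski dense image. We do not assume that $\rho$ is discrete or faithful. We say that $\rho$ \emph{extends} if it is the restriction of a Lie group isomorphism $G_1\to G_2$.

Write $\F_i$ for the Furstenberg boundary of $G_i$ and $\La\subset\F_1$ for the limit set of $\Ga$. A \emph{boundary map} is a $\rho$-equivariant continuous embedding $f:\La\to\F_2$. The problem of conformal measure rigidity is to decide whether $\rho$ extends by looking at the image under $f$ of one conformal measure.

\subsection*{Conformal measures}
Let $G$ be semisimple, with Furstenberg boundary $\F=G/P$, simple roots $\Pi\subset \fa^*$, Cartan projection $\mu:G\to\fa^+$ and Iwasawa cocycle $\sigma:G\times\F\to\fa$. For $I\subset\Pi$ let $P_I$ be the standard parabolic subgroup, indexed so that $P_\emptyset=P$ and $P_\Pi=G$. The spaces $G/P_I$ with $I\ne\Pi$ are the \emph{flag varieties} of $G$. If $\psi\in\fa^*$ is orthogonal to $I$, then $\psi(\sigma(g,\xi))$ depends only on $g$ and on the image of $\xi$ in $G/P_I$ \cite[Lemme 6.1]{Q1}.

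\begin{definition}
Let $\Delta<G$ be countable and let $\psi$ be orthogonal to $I$. A probability measure $\nu$ on $G/P_I$ is \emph{$(\Delta,\psi)$-conformal} if
$$\nu(\ga E)=\int_E e^{-\psi(\sigma(\ga,\xi))}\,d\nu(\xi)$$
for all $\ga\in\Delta$ and all Borel sets $E$. It is \emph{coarsely conformal} if the two sides agree up to a uniform multiplicative constant. It is \emph{of divergence type} if $\sum_{\ga\in\Delta}e^{-\psi(\mu(\ga))}=\infty$.
\end{definition}

In rank one, the conformal measures of divergence type are the Patterson--Sullivan measures of the groups of divergence type.

\subsection*{Rigidity in arbitrary rank}
Our main result places no restriction on the ranks or on the geometry of $\Ga$.

\begin{theorem}\label{main}
Let $\Ga<G_1$ be any Zariski dense discrete subgroup, and $\nu$ a $\Ga$-conformal measure of divergence type on $\La$. Let $\rho:\Ga\to G_2$ be a Zariski dense representation with a boundary map $f$. The following are equivalent:
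\begin{enumerate}
\item some $\rho(\Ga)$-conformal measure is not singular to $f_*\nu$;
\item some $\rho(\Ga)$-conformal measure is equivalent to $f_*\nu$;
\item $\rho$ extends.
\end{enumerate}
The implication $(1)\Rightarrow(3)$ also holds for coarsely conformal measures, and for equivariant embeddings of $\La$ into any flag variety of $G_2$.
\end{theorem}

\subsection*{On earlier rigidity theorems}
For two groups of rank one, this is the theorem of Sullivan \cite{Su}, Tukia \cite{Tu} and Yue \cite{Yu}. Already for Fuchsian groups, divergence cannot be dropped \cite{AZ}. Kim and Oh proved $(2)\Leftrightarrow(3)$ for discrete faithful $\rho$ when $G_1$ has rank one, provided that $G_2$ has rank one or that $f$ continuously extends the orbit map \cite[Theorem 1.2]{KO}. They also treated pairs of Borel Anosov representations. Kim \cite{Ki} extended their theorem to hypertransverse subgroups.

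The strongest earlier result we know is due to Kim and Zimmer \cite[Theorem 1.21]{KZ1}. It allows coarsely conformal measures, partial flag varieties and measurable injective maps $f$, but it requires $\Ga$ to be \emph{transverse}. This means that, for some set $\theta$ of simple roots, $\alpha(\mu(\ga))\to\infty$ on $\Ga$ for all $\alpha\in\theta$, and distinct limit flags of the corresponding type are in general position. Theorem \ref{main} needs neither condition. For instance, $\Ga$ may contain a lattice of a maximal split torus, which in higher rank excludes transversality for every $\theta$. See also \cite[Remark 9.15]{KZ1} for a variant of their theorem for non-transverse groups.

\subsection*{Measurable boundary maps}
Following \cite{KO}, consider the self-joining
$$\Ga_\rho=\{(\ga,\rho(\ga)):\ga\in\Ga\}<G_1\times G_2$$
and its limit set $\La_\rho\subset\F_1\times\F_2$. For a simple root $\alpha$ of a semisimple group $G$, an \emph{$\alpha$-fibre} is a fibre of $G/P\to G/P_{\{\alpha\}}$. For $\mathrm{PSL}_d(\mathbb R)$ this is a circle of full flags which agree in all dimensions but one. We deduce Theorem \ref{main} from the following.

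\begin{theorem}\label{meas}
Let $Y_i$ be a flag variety of $G_i$, and $\nu$ a coarsely $(\Ga,\psi)$-conformal measure of divergence type on $Y_1$. If $Y_1\ne\F_1$, assume that $\Ga$ acts amenably on $(Y_1,\nu)$. Let $f:Y_1\to Y_2$ be measurable, $\rho$-equivariant and injective on a $\nu$-conull set. Suppose that some coarsely $\rho(\Ga)$-conformal measure is not singular to $f_*\nu$. Then at least one of the following holds:
\begin{enumerate}
\item $\rho$ extends;
\item $\rank G_1\ge2$, and $\La_\rho$ is a union of $\alpha$-fibres for some simple root $\alpha$ of $G_1$ with $\langle\psi,\alpha\rangle>0$.
\end{enumerate}
\end{theorem}

In case (2), $\La$ is also a union of $\alpha$-fibres. So on $\F_1$, measurable rigidity holds for \emph{every} Zariski dense discrete subgroup whose limit set contains no such fibre. For a $\theta$-transverse group and a conformal measure of divergence type on its flag variety, amenability is proved in \cite{KZ2}, and antipodality excludes (2). Thus we also recover the theorem of Kim and Zimmer for these measures.

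\begin{remark}
We do not know whether alternative (2) can be deleted when $f$ is only measurable. Its conditions can hold for higher rank lattices as far as $\La$ is concerned, and there Margulis superrigidity gives (1). We leave the remaining cases open.
\end{remark}

\subsection*{Graph-conformal measures and the proof}
In the setting of Theorem \ref{main}, the measure $\nug=(\mathrm{id}\times f)_*\nu$ is $\Ga_\rho$-conformal. As in \cite{KO}, rigidity comes from its essential subgroup $\mathsf E_{\nug}(\Ga_\rho)<\fa_1\oplus\fa_2$, defined in Section \ref{s.ess}. The next theorem extends the main implication of \cite[Theorem 1.8]{KO}.

\begin{theorem}\label{graph}
Let $\Ga,\nu,\rho,f$ be as in Theorem \ref{main}. If $\rho$ does not extend, then $\nug$ is ergodic, $\mathsf E_{\nug}(\Ga_\rho)=\fa_1\oplus\fa_2$, and the Burger--Roblin measure of $\nug$ is $NM$-ergodic.
\end{theorem}

The difficulty is that, without transversality, two shadows may cross instead of being nested, so no covering lemma is available. We show that if crossings occur near every loxodromic axis, then the space of Weyl chambers over $\La_\rho$ has an extra Weyl group symmetry. Such a symmetry produces rational vector fields tangent to $\La_\rho$, and these force $\La_\rho$ to be a union of fibres (Theorem \ref{weyl}). The graph of an embedding contains no fibre. Hence some axis has no crossings nearby, and the shadows attached to that one axis suffice for a density theorem.

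Weyl group symmetries of limit sets appear in the work of Quint \cite{Q2} and Kleiner--Leeb \cite{KL} on convex cocompact groups. Building Patterson--Sullivan theory on one good axis is the idea behind the work of Coulon \cite{Co} and Yang \cite{Ya} on contracting elements. Our second moment estimate follows the pattern of \cite{AS,Ro}, and the use of essential values comes from \cite{Sc,Ro,LO,KO}.

\subsection*{Organization}
Section \ref{s.pre} fixes notation. Section \ref{s.weyl} treats Weyl group symmetries. In Section \ref{s.dens} we choose the axis and prove the density theorem. Section \ref{s.ess} computes essential values, and Section \ref{s.proof} proves the three theorems above.

\section{Preliminaries}\label{s.pre}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Fix an Iwasawa decomposition $G=KAN$. Let $M$ be the centralizer of $A$ in $K$, and $P=MAN$. Let $\fa^+$ be the closed chamber on which the roots of $N$ are nonnegative, and $A^+=\exp\fa^+$. Let $W$ be the Weyl group, with elements represented in $K$, let $w_0$ be its longest element, and put $U=w_0Nw_0^{-1}$. Gothic letters denote Lie algebras.

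We use the inner product on $\fg$ given by the Killing form and the Cartan involution. For $a\in MA^+$, the maps $\Ad(a)|_{\fu}$ and $\Ad(a^{-1})|_{\mathfrak n}$ then have norm at most $1$. Multiplication $U\times M\times A\times N\to G$ is a diffeomorphism onto the Zariski open set $UP$.

For $g\in G$ put $g^+=gP$ and $g^-=gw_0P$. Two flags are \emph{opposite} if they have the form $g^+,g^-$; they determine $g$ up to right multiplication by $MA$. The flags opposite to $g^-$ are the $guP$ with $u\in U$, and the stabilizer of $e^-$ is $MAU$.

\subsection*{Cartan projection and Iwasawa cocycle}
These are defined by $g\in K\exp(\mu(g))K$ and $gk\in K\exp(\sigma(g,kP))N$ for $k\in K$. We have $\sigma(gh,\xi)=\sigma(g,h\xi)+\sigma(h,\xi)$. For $h,h'$ in a compact set, $\mu(hgh')=\mu(g)+O(1)$ \cite[Lemme 4.6]{B1}. For $a\in M\exp v$ and $u\in U$, the cocycle relation gives
\begin{equation}\label{iw}
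\sigma(a,uP)=v+\sigma(aua^{-1},P)-\sigma(u,P).
\end{equation}

\begin{lemma}\label{equi}
Every sequence $g_k\in G$ has a subsequence along which $\sigma(g_k,\cdot)-\mu(g_k)$ converges locally uniformly on a nonempty Zariski open subset of $\F$.
\end{lemma}
\begin{proof}
Write $g_k=\kappa_ka_k\kappa_k'\in KA^+K$. We may assume that $\kappa'_k\to\kappa'$ and that $\Ad(a_k)|_\fu$ converges. Since $\sigma(g_k,\xi)=\sigma(a_k,\kappa_k'\xi)$, formula \eqref{iw} gives the claim on $\kappa'^{-1}UP/P$.
\end{proof}

\subsection*{Limit set}
An element $b$ is \emph{loxodromic} if $b\in gM\exp(\la(b))g^{-1}$ for some $g\in G$ and $\la(b)\in\operatorname{int}\fa^+$. Its attracting and repelling flags are $y_b=g^+$ and $y_{b^{-1}}=g^-$, and $\sigma(b,y_b)=\la(b)$. In this section and the next, $\Delta<G$ is a Zariski dense discrete subgroup.

\begin{theorem}[Benoist {\cite[\S3.6]{B1}, \cite{B2}}]\label{ben}
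There is a unique minimal closed $\Delta$-invariant set $\La_\Delta\subset\F$, and it is Zariski dense. As $b$ ranges over the loxodromic elements of $\Delta$, the pairs $(y_b,y_{b^{-1}})$ form a dense subset of $\La_\Delta\times\La_\Delta$, and the vectors $\la(b)$ generate a dense subgroup of $\fa$.
\end{theorem}

We use two consequences freely. Every nonempty open subset of $\La_\Delta$ is Zariski dense, because finitely many of its translates cover $\La_\Delta$ and $\F$ is irreducible. Also, the support of every nonzero quasi-invariant measure contains $\La_\Delta$.

\begin{lemma}\label{trans}
Every nonempty $\Delta$-invariant open subset of $\La_\Delta\times\La_\Delta$ is dense.
\end{lemma}
\begin{proof}
Let $D_1,D_1',D_2,D_2'\subset\La_\Delta$ be nonempty and open. Choose a loxodromic $b\in\Delta$ with $y_b\in D_2$ and $y_{b^{-1}}\in D_1'$. Choose $x\in D_1$ opposite to $y_{b^{-1}}$ and $y\in D_2'$ opposite to $y_b$. For large $k$, the element $b^k$ maps $(x,b^{-k}y)\in D_1\times D_1'$ into $D_2\times D_2'$.
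\end{proof}

\begin{lemma}\label{pos}
If $\F$ carries a coarsely $(\Delta,\psi)$-conformal measure $\nu$, then $\langle\psi,\alpha\rangle>0$ for some $\alpha\in\Pi$.
\end{lemma}
\begin{proof}
Otherwise $\psi\le0$ on $\fa^+$. Let $b\in\Delta$ be loxodromic, and let $D$ be a compact neighborhood of $y_b$ made of flags opposite to $y_{b^{-1}}$. By \eqref{iw}, there is $c>0$ with $1\ge\nu(b^kD)\ge ce^{-k\psi(\la(b))}$ for all $k\ge1$. Hence $\psi(\la(b))=0$, and so $\psi=0$. As $b^kD$ shrinks to $y_b$, this point is an atom. Its orbit is infinite and, since $\psi=0$, consists of atoms with masses bounded below. This is impossible.
\end{proof}

\section{Weyl group symmetries of limit sets}\label{s.weyl}
In this section we write $\La=\La_\Delta$, and set
$$\tilde\La=\{g\in G:g^+\in\La\},\qquad \Omega=\{g\in G:g^+,g^-\in\La\}.$$
The closed subgroup $Q=\{h\in G:\tilde\La h=\tilde\La\}$ contains $P$. So $Q=P_I$ for a unique subset $I=I(\Delta)$ of $\Pi$. A simple root $\alpha$ lies in $I$ exactly when $\La$ is a union of $\alpha$-fibres. Let $\pi:\F\to G/Q$ be the projection.

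\begin{theorem}\label{weyl}
Suppose that $\Omega w\subset\Omega$ for some $w\in W$, and let $G_1$ be a simple factor of $G$. Then the positive roots of $G_1$ outside the span of $I(\Delta)$ all have the same sign on $w(\operatorname{int}\fa^+)$.
\end{theorem}

\subsection*{Vector fields tangent to the limit set}
Call a vector $X$ at $y\in\La$ a \emph{two-sided tangent} if, in a chart, each of $\pm X$ is a limit of vectors $(y_k-y)/\e_k$ with $y_k\in\La$ and $\e_k\to0^+$. This does not depend on the chart. A rational vector field on $\F$ is \emph{tangent to $\La$} if, on some nonempty Zariski open set, it is regular and its value at each point of $\La$ is a two-sided tangent.

\begin{lemma}\label{field}
A rational vector field $V$ tangent to $\La$ is tangent to the fibres of $\pi$.
\end{lemma}
\begin{proof}
All $\Delta$-translates of $V$ are tangent to $\La$. Choose translates $V_1,\dots,V_d$ which are linearly independent at some point, with $d$ maximal. Let $O$ be a nonempty Zariski open set on which they are regular, independent, and give two-sided tangents along $\La$. Let $\mathcal D$ be the distribution they span on $O$.

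By maximality, every translate of $V$ takes values in $\mathcal D$. So $\delta_*\mathcal D_y=\mathcal D_{\delta y}$ whenever $\delta\in\Delta$ and $y,\delta y\in O$. The regular map $g\mapsto g_*^{-1}\mathcal D_{gP}$, from $\{g:gP\in O\}$ to the Grassmannian of $\fg/\fp$, is therefore constant along each coset $\Delta g$. By Zariski density it is constant, say equal to $\mathfrak d/\fp$. Thus $\mathcal D$ extends to a $G$-invariant distribution. It suffices to show that $\mathfrak d\subset\fq$.

We use an argument of Bony \cite{Bo}. Let $X\in\mathfrak d$, $g\in G$ and $c(t)=g\exp(tX)P$. This curve is tangent to $\mathcal D$. Suppose that $c(t_0)\in\La$. By minimality we may translate by $\Delta$ and assume that $c(t_0)\in O$. In a Euclidean chart, for $t$ near $t_0$, write $c'(t)=\sum a_i(t)V_i(c(t))$. The function $r(t)=\operatorname{dist}(c(t),\La)^2$ is Lipschitz. Suppose it is differentiable at $t$, and let $y\in\La$ be nearest to $c(t)$. Then $c(t)-y$ is orthogonal to every two-sided tangent at $y$, so
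$$|r'(t)|=2|\langle c(t)-y,c'(t)\rangle|=2\Big|\sum_i a_i(t)\langle c(t)-y,V_i(c(t))-V_i(y)\rangle\Big|\le Cr(t).$$
By Gronwall's inequality, $r=0$ near $t_0$. Hence $\{t:c(t)\in\La\}$ is open and closed. This shows that $\exp(tX)\in Q$ for all $t$.
\end{proof}

\subsection*{Proof of Theorem \ref{weyl}}
Since $w$ has finite order modulo $M$, we have $\Omega w=\Omega$. Put
$$U'=U\cap wUw^{-1},\qquad U''=U\cap wNw^{-1}.$$
For a positive root $\beta$, the space $\fg_{-\beta}$ lies in $\fu'$ if $\beta>0$ on $w(\operatorname{int}\fa^+)$, and in $\fu''$ otherwise. Multiplication $U'\times U''\to U$ is an isomorphism of varieties. So each left coset of $U'$ meets each left coset of $U''$ in exactly one point.

\medskip\noindent\textbf{Step 1: involutions preserving $\La\times\La$.}
Let $x,y\in\F$ be opposite to $\zeta$. Choose $g$ with $g^-=\zeta$, and write $x=gx_0P$ and $y=gy_0P$ with $x_0,y_0\in U$. Define
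$$[x,y]_\zeta=gz_0P,\qquad\text{where }\{z_0\}=x_0U'\cap y_0U''.$$
This does not depend on $g$, because $MA$ normalizes $U'$ and $U''$. The map
$$\tau_\zeta(x,y)=([y,x]_\zeta,[x,y]_\zeta)$$
exchanges the $U'$-cosets of the two points and keeps their $U''$-cosets. It is therefore an involution.

We claim that $[x,y]_\zeta\in\La$ if $x,y,\zeta\in\La$. Choose $g$ with $g^+=x$ and $g^-=\zeta$, and write $y=gu'u''P$ with $u'\in U'$ and $u''\in U''$. Then $g$ and $gu'u''$ lie in $\Omega$, and hence so do $gw$ and $gu'u''w$. Now
$$(gu'w)^+=(gu'u''w)^+\quad\text{and}\quad(gu'w)^-=(gw)^-.$$
So $gu'w\in\Omega$, whence $gu'\in\Omega$. Since $[x,y]_\zeta=gu'P$, the claim follows.

\medskip\noindent\textbf{Step 2: comparing nearby involutions.}
After conjugating $\Delta$, we may assume that $\zeta_0=e^-$ lies in $\La$. For $n\in N$, let $h_n(x,y)$ be the second component of $\tau_{n\zeta_0}\tau_{\zeta_0}(x,y)$. We claim that, wherever it is defined,
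\begin{equation}\label{vert}
\pi(h_n(x,y))=\pi(y).
\end{equation}

Write $\fu=\fu_Q\oplus(\fu\cap\fq)$, where $\fu_Q$ is a sum of root spaces, and let $\operatorname{pr}:\fu\to\fu_Q$ be the projection. Identify $\fu$ with $UP/P$ by $(X,Y)\mapsto\exp X\exp Y\,P$. In this chart $\pi$ is $\operatorname{pr}$, and $\La$ is invariant under translation by $\fu\cap\fq$. The map $(n,x,y)\mapsto h_n(x,y)$ is rational, it is regular along $\{e\}\times\fu\times\fu$, and $h_e(x,y)=y$. Hence
$$\operatorname{pr}(h_n(x,y)-y)=\frac{R(n,x,y)}{q(n,x,y)}$$
for a $\fu_Q$-valued polynomial $R$ and a real polynomial $q$, with $R(e,\cdot,\cdot)=0$ and $q(e,0,0)\ne0$.

Suppose that \eqref{vert} fails, so that $R\ne0$. Every neighborhood of $\zeta_0$ in $\La$ is Zariski dense. So there are $n_k\to e$ with $n_k\zeta_0\in\La$ and $R(n_k,\cdot,\cdot)\ne0$. These polynomials lie in a finite-dimensional space, and their norms $\e_k$ tend to $0$. Along a subsequence, $R(n_k,\cdot,\cdot)/\e_k\to R_\infty\ne0$. Fix $x\in\La\cap\fu$ such that neither $R_\infty(x,\cdot)$ nor $q(e,x,\cdot)$ vanishes identically, and put
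$$V(y)=R_\infty(x,y)/q(e,x,y).$$

Let $y\in\La\cap\fu$ with $q(e,x,y)\neq0$. By Step 1, $h_{n_k}(x,y)\in\La$ for large $k$. Hence $\La$ contains
$$y+\operatorname{pr}(h_{n_k}(x,y)-y)=y+\e_kV(y)+o(\e_k).$$
Next, $(x_k,y_k)=\tau_{\zeta_0}\tau_{n_k\zeta_0}(x,y)$ lies in $\La\times\La$ and tends to $(x,y)$. Since the $\tau_\zeta$ are involutions, $h_{n_k}(x_k,y_k)=y$. Hence $\La$ also contains
$$y+\operatorname{pr}(y_k-y)=y-\frac{R(n_k,x_k,y_k)}{q(n_k,x_k,y_k)}=y-\e_kV(y)+o(\e_k).$$
So $V$ is tangent to $\La$. But $V$ is nonzero and takes values in $\fu_Q$, which contradicts Lemma \ref{field}. This proves \eqref{vert}.

\medskip\noindent\textbf{Step 3: conclusion.}
Fix $n\in N$. For $u\in U'$ we have $\tau_{\zeta_0}(P,uP)=(P,uP)$. So, for $u$ near $e$,
$$h_n(P,uP)=[P,uP]_{n\zeta_0}=n\varphi(u)P,$$
where $\varphi(u)\in U'$ is smooth in $u$ and $\varphi(e)=e$. Differentiating \eqref{vert} at $u=e$ gives $\fu'\subset\Ad(n)\fu'+\fq$. Thus $\fu'+\fq$ is invariant under $N$, and hence under $P$. For $u\in U''$ near $e$ we have instead $h_n(P,uP)=[uP,P]_{n\zeta_0}\in nU''P$. In the same way, $\fu''+\fq$ is $P$-invariant.

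Let $X$ be a nonzero vector in the lowest root space of $\fg_1$. As $[\fu,X]=0$ and $\fg=\fp\oplus\fu$, the Poincar\'e--Birkhoff--Witt theorem shows that the $\fp$-module generated by $X$ is the ideal generated by $X$, namely $\fg_1$. Since $X$ lies in $\fu'$ or in $\fu''$, we get $\fg_1\subset\fu'+\fq$ or $\fg_1\subset\fu''+\fq$. This is the assertion of the theorem. \qed

\section{A density theorem for self-joinings}\label{s.dens}
Let $G=G_1\times G_2$ and $\Delta=\Ga_\rho$. A subscript $1$ denotes the component in $G_1$, and we regard $\fa_1^*$ as a subspace of $\fa^*$. Put
$$J=I(\Delta)\cap\Pi_1\ \text{ if }\rank G_1\ge2,\qquad J=\emptyset\ \text{ if }\rank G_1=1.$$
In this section and the next we assume:
\begin{enumerate}
\item[(H1)] $\Delta$ is Zariski dense in $G$;
\item[(H2)] $\nu$ is a coarsely $(\Delta,\psi)$-conformal measure of divergence type on $\F=\F_1\times\F_2$, with $\psi\in\fa_1^*$;
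\item[(H3)] $\langle\psi,\alpha\rangle\le0$ for all $\alpha\in J$.
\end{enumerate}

\begin{theorem}\label{dens}
The measure $\nu$ is $\Delta$-ergodic. Moreover, there is an open set $O\subset\F$ meeting $\La_\rho$ such that, for every Borel set $E$ with $\nu(E)>0$,
$$\inf_{\ga\in\Delta}\nu(O\setminus\ga^{-1}E)=0.$$
\end{theorem}

By Lemma \ref{pos} and (H3), $J\ne\Pi_1$. Let $\Theta$ be the set of positive roots of $G_1$ outside the span of $J$. It contains the sum of the simple roots along any simple path in the Dynkin diagram which starts outside $J$. As the diagram is connected, $\Theta$ spans $\fa_1^*$. Put
$$\ell=\sum_{\beta\in\Theta}\beta,\qquad \mathcal C=\{v\in\fa:\beta(v)\ge0\text{ for all }\beta\in\Theta\}\supset\fa^+.$$
There is $c>0$ such that, for all $v\in\mathcal C$,
\begin{equation}\label{cone}
\|v_1\|\le c\,\ell(v),\qquad \ell(\mu(\exp v))=\ell(v),\qquad\psi(\mu(\exp v))\le\psi(v).
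\end{equation}
The first inequality holds because $\Theta$ spans $\fa_1^*$. For the rest, choose $w$ in the Weyl group of $J$ with $\alpha(wv_1)\ge0$ for all $\alpha\in J$. This group permutes $\Theta$, so $wv_1\in\fa_1^+$ and $\ell(wv_1)=\ell(v_1)$. Finally, $wv_1-v_1$ is a nonnegative combination of the coroots of $J$, on which $\psi\le0$ by (H3).

\subsection*{An axis without crossings}
Call $w\in W$ \emph{mixed} if the roots of $\Theta$ do not all have the same sign on $w(\operatorname{int}\fa^+)$. If $\rank G_1=1$, no element is mixed. For each mixed $w$, the set
$$\{(g^+,g^-):g\in\Omega,\ gw\notin\Omega\}$$
is open in $\La_\rho\times\La_\rho$ and $\Delta$-invariant. It is nonempty by Theorem \ref{weyl}, and so dense by Lemma \ref{trans}. By Theorem \ref{ben}, there is a loxodromic $b\in\Delta$ such that $(y_b,y_{b^{-1}})$ lies in all these sets.

Conjugating $\Delta$ and translating $\nu$ accordingly changes $\mu$ and $\sigma$ by bounded amounts. It affects neither the hypotheses nor the conclusion of Theorem \ref{dens}. So for the rest of this section we assume that
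\begin{equation}\label{axis}
b\in M\exp\la\ \text{ with }\la\in\operatorname{int}\fa^+,\qquad w\notin\Omega\ \text{ for every mixed }w.
\end{equation}

\begin{prop}\label{return}
There are a symmetric bounded neighborhood $B$ of $e$ in $G$ and $r>0$ such that, whenever $\Delta$ meets $BM\exp(v)B$, either $\|v_1\|\le r$ or $v\in\mathcal C\cup-\mathcal C$.
\end{prop}
\begin{proof}
Otherwise there are $\delta_k\in\Delta\cap g_kM\exp(v_k)h_k$ with $g_k,h_k\to e$, $\|(v_k)_1\|\to\infty$ and $v_k\notin\mathcal C\cup-\mathcal C$. Pass to a subsequence along which $\beta(v_k)$ has constant sign and a limit in $[-\infty,\infty]$, for every root $\beta$ of $G$. Some root in $\Theta$ has an infinite limit. Replacing $\delta_k$ by $\delta_k^{-1}$ if necessary, we obtain $\beta_+,\beta_-\in\Theta$ with $\beta_+(v_k)\to+\infty$ and $\beta_-(v_k)<0$.

Let $j_k\to\infty$ so slowly that $g_k'=b^{-j_k}g_kb^{j_k}\to e$, and that $j_k=o(|\beta(v_k)|)$ for each root $\beta$ with an infinite limit. Then
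$$\delta_k'=b^{-j_k}\delta_k\in g_k'M\exp(v_k')h_k,\qquad v_k'=v_k-j_k\la.$$
Every root tends to $+\infty$ or $-\infty$ along $v_k'$. Moreover $\beta_+(v'_k)\to+\infty$ and $\beta_-(v'_k)\to-\infty$. So $v_k'$ eventually lies in $w\fa^+$ for one mixed $w$, and its distance to the walls tends to infinity.

It follows that $\delta_k'\xi\to wP$ for every $\xi\in wUP/P$. This cell meets $\La_\rho$, so $wP\in\La_\rho$. Since $-v_k'\in ww_0\fa^+$, the same argument for $\delta_k'^{-1}$ gives $ww_0P\in\La_\rho$. Thus $w\in\Omega$, contradicting \eqref{axis}.
\end{proof}

\subsection*{Shadows}
Let $U_\e$ and $N_\e$ be the exponentials of the open $\e$-balls in $\fu$ and $\mathfrak n$. Put
$$O=U_\e P/P,\qquad S=\Delta\cap U_\e MA^+N_\e.$$
Since $y_b=P\in O$, we have $\nu(O)>0$. Define $v(\ga)\in\fa^+$, for $\ga\in S$, by $\ga\in U_\e M\exp(v(\ga))N_\e$, and set
$$|\ga|=\ell(v(\ga))\ge0,\qquad\omega(\ga)=e^{-\psi(v(\ga))}.$$
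We call $\ga O$ the \emph{shadow} of $\ga$. Note that $bO\subset O$, $Sb\subset S$, $v(\ga b)=v(\ga)+\la$ and $\mu(\ga)=v(\ga)+O(1)$.

Write $\ga=uan\in S$ with $a\in M\exp v(\ga)$, and let $u'\in U_\e$. If $\e$ is small, then $nu'=u''a''n''$, where $u''\in U$, $a''\in MA$ and $n''\in N$ are close to $e$ and depend smoothly on $(n,u')$. Then
$$\ga=\tilde u\cdot aa''\cdot n''u'^{-1}\quad\text{and}\quad \ga u'P=\tilde uP,\qquad\text{where }\tilde u=u(au''a^{-1}).$$
Recall that conjugation by $a$ does not expand $\fu$. Fixing $\e$ small enough, we therefore have:
\begin{enumerate}
\item[(S1)] If $\tilde u\in U$ and $\tilde uP\in\ga O$, then $\ga\in\tilde uM\exp(v)B$ for some $v$ with $\|v-v(\ga)\|\le1$. Every point of $\ga O$ has the form $\tilde uP$.
\item[(S2)] $\sigma(\ga,\cdot)=v(\ga)+O(1)$ on $O$. Hence $\nu(\ga E)\asymp\omega(\ga)\nu(E)$ for all Borel sets $E\subset O$.
\item[(S3)] The maps $\ga|_O$, $\ga\in S$, are uniformly Lipschitz. Hence $\sup_{\ga\in S}\operatorname{diam}(\ga b^jO)\to0$ as $j\to\infty$.
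\end{enumerate}
From now on, the constants in $\lesssim$, $\asymp$ and $O(1)$ depend only on the data fixed so far.

\begin{lemma}\label{meet}
Let $\ga,\ga'\in S$ have intersecting shadows, with $|\ga|\le|\ga'|$, and put $\delta=\ga^{-1}\ga'$. Then
$$\ell(\mu(\delta))\le|\ga'|-|\ga|+O(1)\qquad\text{and}\qquad\omega(\ga')\lesssim\omega(\ga)\,e^{-\psi(\mu(\delta))}.$$
\end{lemma}
\begin{proof}
By (S1), $\delta\in BM\exp(v)B$ with $v=v(\ga')-v(\ga)+O(1)$. So $\mu(\delta)=\mu(\exp v)+O(1)$. If $v\in\mathcal C$, both claims follow from \eqref{cone}. If $-v\in\mathcal C$, then $\|v_1\|\le -c\,\ell(v)\le O(1)$. By Proposition \ref{return}, the only other possibility is $\|v_1\|\le r$. When $v_1$ is bounded, both claims are clear.
\end{proof}

Since $\Ga$ is discrete in $G_1$, only finitely many $\delta\in\Delta$ have $\ell(\mu(\delta))$ below a given bound. So the lemma gives:
\begin{enumerate}
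\item[(S4)] For each $L$ there is $m(L)$ such that each point of $\F$ lies in at most $m(L)$ shadows $\ga O$ with $|\ga|$ in any given interval of length $L$.
\end{enumerate}
Let $S_T=\{\ga\in S:|\ga|\le T\}$, a finite set, and $Z_T=\sum_{\ga\in S_T}\omega(\ga)$. By (S2) and (S4),
\begin{equation}\label{slow}
Z_{T+L}-Z_T\lesssim m(L).
\end{equation}

\begin{lemma}\label{series}
We have $\sum_{\delta\in\Delta,\ \ell(\mu(\delta))\le T}e^{-\psi(\mu(\delta))}\lesssim Z_T+1$. In particular, $Z_T\to\infty$.
\end{lemma}
\begin{proof}
We claim, in the spirit of \cite{AMS}, that there is a finite set $D\subset\Delta$ such that $D\delta D$ meets $S$ for every $\delta\in\Delta$. This gives a map $\delta\mapsto\ga\in S$ with fibres of size at most $(\#D)^2$ and with $v(\ga)=\mu(\delta)+O(1)$. The lemma then follows from \eqref{slow} and (H2).

If the claim fails, there is a sequence $\delta_k\in\Delta$ such that, for all $s,s'\in\Delta$, we have $s\delta_ks'\notin S$ for large $k$. Write $\delta_k=\kappa_ka_k\kappa_k'\in KA^+K$. We may assume that $\kappa_k\to\kappa$ and $\kappa_k'\to\kappa'$. By Zariski density there is $s\in\Delta$ with $s\kappa\in UP$. Then $s\kappa_k=u_kp_k$ with $u_k\in U$ and $p_k\in P$ convergent. The sequence $p_k'=a_k^{-1}p_ka_k$ is bounded, so we may assume that $p_k'\to p'$. Choose $s'\in\Delta$ with $p'\kappa's'\in UP$. Then $p_k'\kappa_k's'=u_k'a_k'n_k\in U(MA)N$ with convergent factors, and
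$$s\delta_ks'=u_k(a_ku_k'a_k^{-1})\cdot a_ka_k'\cdot n_k.$$
The $U$- and $N$-components are bounded, and the logarithm of the $A$-component stays within bounded distance of $\fa^+$. So for one large $j$, we have $b^js\delta_ks'b^j\in S$ for all large $k$. This is a contradiction.
\end{proof}

\subsection*{The second moment}
For $j\ge1$ let $\mathcal N_{j,T}=\sum_{\ga\in S_T}\mathbf 1_{\ga b^jO}$.

\begin{prop}\label{moment}
There is $C_0$, independent of $j$, such that for each $j$ and all sufficiently large $T$,
$$\int\mathcal N_{j,T}^2\,d\nu\le C_0\Big(\int\mathcal N_{j,T}\,d\nu\Big)^2.$$
\end{prop}
\begin{proof}
Put $\omega_j=e^{-j\psi(\la)}$ and $L_j=j\ell(\la)$. By (S2), $\int\mathcal N_{j,T}\,d\nu\asymp\omega_jZ_T$, which tends to infinity with $T$. We must bound the sum of $\nu(\ga b^jO\cap\ga'b^jO)$ over $\ga,\ga'\in S_T$.

By (S4), the pairs with $\big||\ga'|-|\ga|\big|\le L_j$ contribute at most $m(2L_j)\int\mathcal N_{j,T}\,d\nu$. For large $T$ this is at most $(\int\mathcal N_{j,T}\,d\nu)^2$.

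For the other pairs we may assume, by symmetry, that $|\ga'|\ge|\ga|+L_j=|\ga b^j|$. If the intersection is nonempty, then Lemma \ref{meet} applies to $\ga b^j$ and $\ga'$. So $\delta=(\ga b^j)^{-1}\ga'$ satisfies $\ell(\mu(\delta))\le T+O(1)$ and
$$\nu(\ga'b^jO)\asymp\omega_j\,\omega(\ga')\lesssim\omega_j^2\,\omega(\ga)\,e^{-\psi(\mu(\delta))}.$$
The pair $(\ga,\delta)$ determines $\ga'$. By Lemma \ref{series} and \eqref{slow}, these pairs contribute $\lesssim\omega_j^2Z_T(Z_T+1)$, with a constant independent of $j$.
\end{proof}

\subsection*{Proof of Theorem \ref{dens}}
For each $j$ fix a large $T_j$ as in Proposition \ref{moment}, and let $\phi_j=\mathcal N_{j,T_j}/\int\mathcal N_{j,T_j}\,d\nu$. Let $\mathbb E_j$ denote the average over $\ga\in S_{T_j}b^j$ with weights proportional to $\nu(\ga O)$. For a Borel set $E$ and $\ga\in S$, put $d_E(\ga)=\nu(E\cap\ga O)/\nu(\ga O)$. By (S2) and the Cauchy--Schwarz inequality,
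\begin{equation}\label{avg}
d_E(\ga)\asymp\nu(O\cap\ga^{-1}E),\qquad \mathbb E_jd_E=\int_E\phi_j\,d\nu\le\sqrt{C_0\,\nu(E)}.
\end{equation}

Given $E$ and $\eta>0$, choose compact sets $E_1\subset E$ and $E_2\subset\F\setminus E$ such that $E_0=\F\setminus(E_1\cup E_2)$ has measure less than $\eta$. By (S3), for large $j$ no shadow $\ga O$ with $\ga\in Sb^j$ meets both $E_1$ and $E_2$. For such $\ga$ we have $\min(d_E,1-d_E)\le d_{E_0}$. As $\eta$ is arbitrary, \eqref{avg} gives
\begin{equation}\label{zeroone}
\mathbb E_j\min(d_E,1-d_E)\to0\qquad(j\to\infty).
\end{equation}

Suppose that $E$ is invariant and $0<\nu(E)<1$. The restrictions of $\nu$ to $E$ and to its complement are quasi-invariant, so both give positive mass to $O$. By \eqref{avg}, $d_E$ and $1-d_E$ are bounded below on $S$. This contradicts \eqref{zeroone}, so $\nu$ is ergodic.

Now let $\nu(E)>0$. Along a subsequence, $\phi_j$ converges weakly in $L^2(\nu)$ to some $\phi\ge0$ with $\int\phi\,d\nu=1$. By ergodicity we may replace $E$ by a translate and assume that $\int_E\phi\,d\nu>0$. Then $\mathbb E_jd_E$ does not tend to $0$. If we had $d_E\le1-\eta$ on $S$ for some $\eta>0$, then $d_E\le\eta^{-1}\min(d_E,1-d_E)$, contradicting \eqref{zeroone}. So $\sup_Sd_E=1$. Since $\nu(O\setminus\ga^{-1}E)\asymp1-d_E(\ga)$, the theorem follows. \qed

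\section{Essential subgroups}\label{s.ess}
A vector $v\in\fa$ is an \emph{essential value} for $\nu$ if, for every Borel set $E$ with $\nu(E)>0$ and every $\eta>0$, there is $\ga\in\Delta$ with
$$\nu\{\xi\in E\cap\ga^{-1}E:\|\sigma(\ga,\xi)-v\|<\eta\}>0.$$
The essential values form a closed subgroup $\mathsf E_\nu(\Delta)$ of $\fa$ \cite{Sc}. This is the essential subgroup of \cite[Definition 3.3]{KO}, written in terms of $\sigma$.

\begin{theorem}\label{ess}
Under {\rm(H1)--(H3)}, we have $\mathsf E_\nu(\Delta)=\fa$.
\end{theorem}
\begin{proof}
By Theorem \ref{ben}, it suffices to show that $\la(\delta)$ is an essential value for every loxodromic $\delta\in\Delta$. Fix $E$ and $\eta$. Theorem \ref{dens} gives $\ga_k\in\Delta$ with $\nu(O\setminus\ga_k^{-1}E)\to0$. By Lemma \ref{equi}, we may assume that $\sigma(\ga_k,\cdot)-\mu(\ga_k)$ converges locally uniformly on a nonempty Zariski open set $O'$.

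The set $O\cap O'$ meets $\La_\rho$. By minimality, we may conjugate $\delta$ in $\Delta$ so that $y_\delta\in O\cap O'$. Then $y_\delta$ has a neighborhood $D$ with $D\cup\delta D\subset O$ such that, for all $x\in D$ and all large $k$,
$$\|\sigma(\delta,x)-\la(\delta)\|<\eta/2,\qquad\|\sigma(\ga_k,\delta x)-\sigma(\ga_k,x)\|<\eta/2.$$
The measure of $D_k=\{x\in D:\ga_kx\in E,\ \ga_k\delta x\in E\}$ tends to $\nu(D)>0$. Fix a large $k$ and put $\ga=\ga_k\delta\ga_k^{-1}$. The set $\ga_kD_k$ has positive measure and lies in $E\cap\ga^{-1}E$. For $x\in D_k$,
$$\sigma(\ga,\ga_kx)=\sigma(\ga_k,\delta x)+\sigma(\delta,x)-\sigma(\ga_k,x),$$
which is within $\eta$ of $\la(\delta)$.
\end{proof}

\section{Proofs of the rigidity theorems}\label{s.proof}
We first recall a standard fact; compare \cite[Lemma 4.2]{KO}.

\begin{lemma}\label{goursat}
If $\rho$ does not extend, then $\Ga_\rho$ is Zariski dense in $G_1\times G_2$.
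\end{lemma}
\begin{proof}
The Lie algebra of the Zariski closure of $\Ga_\rho$ projects onto the simple algebras $\fg_1$ and $\fg_2$. If it is proper, it is the graph of an isomorphism $\fg_1\to\fg_2$. Since $\Ga_\rho$ normalizes this graph, the isomorphism intertwines $\Ad(\ga)$ and $\Ad(\rho(\ga))$. As the centers are trivial, it integrates to an extension of $\rho$.
\end{proof}

\subsection*{Proof of Theorem \ref{meas}}
Suppose that both alternatives fail. Then (H1) and (H3) hold for $\Delta=\Ga_\rho$. After discarding a null set, $f$ is Borel, equivariant and injective on an invariant Borel set. It is then a Borel isomorphism onto its image.

We first lift $\nu$ to $\F=\F_1\times\F_2$, using amenability as in \cite{KZ2}. A discrete subgroup of $G_1$ acts topologically amenably on $\F_1$ \cite[Theorem 5.4.1]{BO}, and hence amenably in Zimmer's sense for every quasi-invariant measure \cite{AR}. So in all cases $\Ga$ acts amenably on $(Y_1,\nu)$. Apply the defining fixed point property \cite[\S4.3]{Z} to the compact convex sets of probability measures on the fibres of $\F\to Y_1\times Y_2$ over the points $(\xi,f(\xi))$. We obtain a measurable equivariant family $\kappa_\xi$ of such measures. (If $Y_i=\F_i$ for both $i$, these are Dirac masses and amenability is not needed.) Put $\tilde\nu=\int\kappa_\xi\,d\nu(\xi)$. Identifying $\Ga$ with $\Delta$, we have
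$$\tilde\nu(\ga E)=\int\kappa_{\ga^{-1}\xi}(E)\,d\nu(\xi)\asymp\int\kappa_\xi(E)e^{-\psi(\sigma(\ga,\xi))}d\nu(\xi)=\int_Ee^{-\psi(\sigma(\ga,x))}d\tilde\nu(x).$$
So $\tilde\nu$ satisfies (H2), and $\mathsf E_{\tilde\nu}(\Delta)=\fa$ by Theorem \ref{ess}.

We finish as in \cite[Lemma 10.21]{LO} and \cite[Proposition 3.6]{KO}. Let $\nu_2$ be a coarsely $(\rho(\Ga),\psi_2)$-conformal measure which is not singular to $f_*\nu$, and let $\varphi\cdot f_*\nu\ne0$ be its absolutely continuous part. Since $f_*\nu$ is quasi-invariant, this part is the restriction of $\nu_2$ to an invariant set. It therefore transforms under $\rho(\Ga)$ as $\nu_2$ does. Pulling it back by $f$ and comparing with $\nu$, we get
$$\varphi(f(\ga\xi))\,e^{-\psi(\sigma(\ga,\xi))}\asymp\varphi(f(\xi))\,e^{-\psi_2(\sigma(\rho(\ga),f(\xi)))}$$
for all $\ga\in\Ga$ and $\nu$-almost all $\xi$. Let $\Phi$ be the pullback of $\varphi\circ f$ to $\F$, and put $\chi(v_1,v_2)=\psi(v_1)-\psi_2(v_2)$. Then, with a uniform constant,
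\begin{equation}\label{cob}
\Phi(\ga x)\asymp e^{\chi(\sigma(\ga,x))}\Phi(x)\qquad\text{for all $\ga\in\Delta$ and $\tilde\nu$-almost all $x$.}
\end{equation}

Choose $t>1$ such that $E=\{1/t<\Phi<t\}$ has positive measure. By \eqref{cob}, $|\chi(\sigma(\ga,x))|$ is bounded for almost all $x\in E\cap\ga^{-1}E$, uniformly in $\ga$. Hence $\chi$ is bounded on $\mathsf E_{\tilde\nu}(\Delta)=\fa$, and so $\chi=0$. Then $\psi=0$, which contradicts Lemma \ref{pos}. \qed

\subsection*{Proof of Theorem \ref{main}}
Let $f$ be an equivariant embedding of $\La$ into a flag variety $Y_2$. The preimage of its graph in $\F_1\times\F_2$ is closed and $\Ga_\rho$-invariant, so it contains $\La_\rho$. For $\alpha\in\Pi_1$, an $\alpha$-fibre has more than one point and has constant second coordinate. As $f$ is injective,
\begin{equation}\label{nofibre}
\La_\rho\text{ contains no $\alpha$-fibre with }\alpha\in\Pi_1.
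\end{equation}
So Theorem \ref{meas} gives $(1)\Rightarrow(3)$, in the stated generality.

If $\rho$ extends, use the extension to identify $G_2$ with $G_1$. Conformal measure classes do not depend on the choice of $K$. There is only one continuous equivariant map $\La\to\F_1$ \cite[Lemma 4.4]{KO}, so $f$ is the inclusion and (2) holds. Finally, $(2)\Rightarrow(1)$ is clear. \qed

\subsection*{Proof of Theorem \ref{graph}}
The measure $\nug$ is $(\Ga_\rho,\psi)$-conformal and of divergence type. Lemma \ref{goursat} gives (H1), and \eqref{nofibre} gives $J=\emptyset$, so (H3) holds. By Theorems \ref{dens} and \ref{ess}, $\nug$ is ergodic and $\mathsf E_{\nug}(\Ga_\rho)=\fa$. For an ergodic conformal measure, this equality is equivalent to the $NM$-ergodicity of the Burger--Roblin measure \cite[Proposition 9.2]{LO}. \qed

\end{document}
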